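\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{asm}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\lev}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ent}{Ent}

\title[An entropy formula for RWRE on $\Z^d$]{An entropy formula for large deviations of random walks in a random environment on $\Z^d$}
\author{Claude}
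\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a nearest-neighbor random walk in a uniformly elliptic i.i.d.\ environment on $\Z^d$, $d\geq2$, we prove that the averaged large deviation rate is the infimum of the quenched rate plus a relative entropy, over laws of the environment that are ergodic along the direction of travel. This extends the one-dimensional formula of Comets, Gantert and Zeitouni to all dimensions. We show that the infimum is attained if and only if the quenched and averaged rates agree. We also prove a full large deviation principle for the quenched probabilities themselves.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the relation between the two large deviation rate functions of a random walk in a random environment (RWRE) on $\Z^d$. Fix $\kappa\in(0,\frac1{2d}]$, and let $\Sigma$ be the set of probability vectors on $\{\pm e_1,\dots,\pm e_d\}$ whose entries are all at least $\kappa$. An \emph{environment} is an element $\w=(\w_x)$ of $\Omega=\Sigma^{\Z^d}$. Under the \emph{quenched} law $P_\w$, the walk $(X_n)$ is the Markov chain that starts at the origin and jumps from $x$ to $x+e$ with probability $\w_x(e)$. If $\w$ is drawn from a measure $\PP$, with expectation $\EE$, then $\EE P_\w(\cdot)$ is the \emph{averaged} law.

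When $\PP$ is i.i.d., $X_n/n$ satisfies a large deviation principle (LDP) under $P_\w$ for $\PP$-a.e.\ $\w$, with a deterministic rate function $I_q$. It also satisfies an LDP under the averaged law, with a rate function $I_a\leq I_q$. For $d=1$ these results are due to Greven and den Hollander \cite{GdH} and to Comets, Gantert and Zeitouni \cite{CGZ}. For $d\geq2$ they are due to Varadhan \cite{Var}, following Zerner's work on the quenched nestling case \cite{Zer}.

The averaged rate can be the smaller one because the environment may take part in the deviation. In one dimension this is expressed by the formula of \cite{CGZ},
\begin{equation}\label{eq:cgz}
 I_a(\xi)=\inf_Q\bigl\{I_q^Q(\xi)+|\xi|\,h(Q|\PP)\bigr\},
\end{equation}
where $Q$ ranges over ergodic laws of the environment, $I^Q_q$ is the quenched rate function under $Q$, and $h(Q|\PP)$ is the specific relative entropy. Versions of \eqref{eq:cgz} were proved for walks with holding times by Dembo, Gantert and Zeitouni \cite{DGZ}, for strips of finite width by Peterson \cite{Pet}, and for random potentials on $\Z$ and on trees by Wiegel \cite{Wie}. Rassoul-Agha, Sepp\"al\"ainen and Yilmaz \cite{RSY} related the two process-level rate functions in environments that are independent in time. They list the connection between the rate functions of RWRE in higher dimensions as an open problem \cite[end of Section 3]{RSY}.

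For $d\geq 2$, the known comparisons of $I_a$ and $I_q$ concern whether they are equal. They agree at the origin and have the same zeros \cite{Var}. For $d\geq4$ they agree on certain open sets, under ballisticity or low disorder assumptions \cite{Yil,BMRS}. Strict inequality was proved for a class of walks with $d=2,3$ by Yilmaz and Zeitouni \cite{YZ}, and recently near the origin for a broad class of planar non-nestling walks by Ram\'irez, Rolla, Sabot and Weng \cite{RRSW}. The latter proof bounds $I_a$ from above by tilting the environment in a tube.

We will prove an exact formula in every dimension $d\geq2$. The proof of \eqref{eq:cgz} does not carry over, because a translation invariant change of the environment in a box of side $n$ has a cost of order $n^d$. We use instead laws that are stationary only along the direction of travel and have finite entropy per unit length. One may think of them as line defects. The change of measure argument used in \cite{CGZ,Pet} shows that each defect gives an upper bound on $I_a$. The difficulty is to construct nearly optimal defects. A favorable piece of environment need not lie in a slab, so its translates along a line overlap, and there is no monotonicity with which to control the overlaps. We show that the piece can be taken to be thin, and that for $d\geq2$ randomly displaced copies of a thin set hardly meet.

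\subsection{Main results}

Except in Theorem \ref{th:gibbs}, we work under the following assumption.

\begin{asm}\label{asm}
The dimension is $d\geq2$, and $\PP=\mu^{\otimes\Z^d}$ for a probability measure $\mu$ on $\Sigma$.
\end{asm}

Write $|\cdot|$ for the $\ell^1$ norm. The results on RWRE that we use are the two LDPs stated above, and the fact that $I_q$ and $I_a$ are finite, convex and continuous on $\{|\xi|\leq1\}$ (see \cite{Var} and \cite[Section 2]{BMRS}). Since $I_a(0)=I_q(0)$, and since the values on $\{|\xi|=1\}$ are determined by continuity, we fix a velocity $\xi\in\R^d$ with
\[
 0<|\xi|<1,\qquad\text{and we set}\quad \rho=1-|\xi| .
\]
After permuting and reflecting coordinates we may assume that $\xi\cdot e_1>0$. Fix any even integer $k$ with $\rho k\geq2d$ and $k\,\xi\cdot e_1\geq2$, and let $v=k\xi$.

Since $v$ need not be a lattice vector, translation by $v$ requires an extra variable. Let $\T=[0,2)^d$, and for $y\in\R^d$ let $[y]$ be the point of $2\Z^d$ with $y-[y]\in\T$. With $(T_y\w)_x=\w_{x+y}$, define
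\[
 \theta(u,\w)=\bigl(u+v-[u+v],\,T_{[u+v]}\w\bigr),\qquad (u,\w)\in\T\times\Omega .
\]
We call $u$ the \emph{phase}. It is the position of an observer relative to the lattice, and $\theta$ moves the observer by $v$. If $\xi$ is rational, one can choose $k$ with $v\in2\Z^d$. The phase is then fixed and can be ignored, and $\theta$ is the usual shift $T_v$.

\begin{defn}
Let $\M$ be the set of $\theta$-invariant probability measures on $\T\times\Omega$, and let $\M^e$ be the set of ergodic ones. We write $\lambda_Q$ for the law of the phase under $Q$, and we call $Q$ \emph{trivial} if $Q=\lambda_Q\otimes\PP$.
\end{defn}

Each $Q\in\M^e$ has a quenched rate at $\xi$. That is, there is a constant $I_Q(\xi)$ such that $Q$-a.s.
\begin{equation}\label{eq:local}
 \lim_{\delta\downarrow0}\liminf_{n\to\infty}\frac1n\log P_\w(|X_n-n\xi|\leq\delta n)
 =-I_Q(\xi),
\end{equation}
and the same holds with $\limsup$ in place of $\liminf$ (Lemma \ref{lem:rates}). If $Q$ is trivial then $I_Q(\xi)=I_q(\xi)$.

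To define the entropy, let $\lev x=\lfloor (x-u)\cdot e_1/(v\cdot e_1)\rfloor$ be the \emph{level} of the site $x$. Let $\G_{[a,b)}$ be the $\sigma$-field generated by the phase and by the environment at the sites with $a\leq\lev x<b$. For any law $Q$ on $\T\times\Omega$, let $H_{[a,b)}(Q)$ be the relative entropy of $Q$ with respect to $\lambda_Q\otimes\PP$ on $\G_{[a,b)}$. For $Q\in\M$ and integers $a<b$, this depends only on $b-a$. It is superadditive because $\PP$ is a product measure, so we can define
\begin{equation}\label{eq:hdef}
 h(Q)=\lim_{m\to\infty}\frac{H_{[0,m)}(Q)}{mk}=\sup_{m\geq1}\frac{H_{[0,m)}(Q)}{mk}\in[0,\infty].
\end{equation}
A walk with velocity $\xi$ crosses $m$ levels in time $mk$. Thus $h(Q)$ is $|\xi|$ times the entropy per unit length, and it corresponds to the term $|\xi|h(Q|\PP)$ in \eqref{eq:cgz}. Our first result is the extension of that formula.

\begin{thm}\label{th:formula}
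Under Assumption \ref{asm}, for every $\xi$ with $0<|\xi|<1$,
\begin{equation}\label{eq:formula}
 I_a(\xi)=\inf_{Q\in\M^e}\bigl\{I_Q(\xi)+h(Q)\bigr\}.
\end{equation}
\end{thm}

\begin{rem}\label{rem:tube}
No assumption of transience, nestling or small disorder is made. The infimum does not change if we allow only laws under which the sites outside some tube of finite radius around $\R\xi$ are i.i.d.\ with law $\mu$, independently of the phase and of the sites inside.
\end{rem}

On a strip, compactness provides an optimal stationary law \cite[Section 5.1]{Pet}. In higher dimensions every nontrivial defect can be improved.

\begin{thm}\label{th:min}
Under Assumption \ref{asm}, if $Q\in\M^e$ is not trivial then $I_Q(\xi)+h(Q)>I_a(\xi)$. Consequently, the infimum in \eqref{eq:formula} is attained if and only if $I_a(\xi)=I_q(\xi)$.
\end{thm}

Both alternatives occur, by the results cited above.

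We will deduce Theorem \ref{th:formula} from a finer statement, which gives the cost of every atypical value of the quenched probability. Let
\[
 R_n(\w)=-\frac1n\log P_\w(X_n=[n\xi]).
\]
In all statements about $R_n$, the index $n$ runs through the multiples of $k$.

\begin{thm}\label{th:ldp}
Under Assumption \ref{asm}, the random variables $R_n$ satisfy an LDP under $\PP$, with speed $n$ and good convex rate function
\[
 J(r)=\begin{cases}
 \lim_{\e\downarrow0}\ \inf\{h(Q):Q\in\M^e,\ I_Q(\xi)<r+\e\} & r\leq I_q(\xi),\\
 \infty & r>I_q(\xi).
 \end{cases}
\]
Moreover, $J(r)=0$ if and only if $r=I_q(\xi)$.
\end{thm}

\begin{cor}\label{cor:moments}
Under Assumption \ref{asm}, for every $s>0$,
\begin{equation}\label{eq:moments}
 \phi(s):=-\lim_{n\to\infty}\frac1n\log\EE\bigl[P_\w(X_n=[n\xi])^s\bigr]
 =\inf_{Q\in\M^e}\bigl\{sI_Q(\xi)+h(Q)\bigr\}.
\end{equation}
Also, $\phi(1)=I_a(\xi)$ and $\lim_{s\downarrow0}\phi(s)/s=I_q(\xi)$.
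\end{cor}

The one-dimensional theory applies to Gibbs environments with summable interactions \cite[Section 1.1]{Pet}. For $d\geq2$, Rassoul-Agha \cite{RA} proved the averaged LDP under a strong mixing condition. Our last result shows that the Gibbs property alone is not enough.

\begin{thm}\label{th:gibbs}
For every $d\geq2$ there are $\pi_+,\pi_-\in\Sigma$ and an ergodic Gibbs field $\sigma\in\{+,-\}^{\Z^d}$ such that, in the environment $\w_x=\pi_{\sigma_x}$, the sequence $X_n/n$ satisfies no LDP with speed $n$ under the averaged law. The interaction is a summable translation invariant pair interaction, and it is nearest-neighbor if $d\geq3$.
\end{thm}

Section \ref{sec:rates} constructs the rates $I_Q(\xi)$, and Section \ref{sec:tails} gives two preliminary bounds on the tails of $R_n$. In Section \ref{sec:ldp} we build the defects and prove Theorem \ref{th:ldp}, Corollary \ref{cor:moments} and Theorem \ref{th:formula}. Theorem \ref{th:min} is proved in Section \ref{sec:min}, and Theorem \ref{th:gibbs} in Appendix \ref{sec:gibbs}.

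\subsection{Notation}

We abbreviate $I_Q(\xi)$ to $I_Q$, and we put $K=\log(1/\kappa)$. Let $B(x,r)=\{y\in\Z^d:|y-x|\leq r\}$. We write $p_n(x,y)$ for the quenched $n$-step transition probability, and we call $c_n(x,y)=-\log p_n(x,y)\geq0$ the \emph{cost}. It depends only on the environment in $B(x,n)$, and
\[
 c_{n+m}(x,z)\leq c_n(x,y)+c_m(y,z).
\]
The binary entropy function is $\Ent(p)=-p\log p-(1-p)\log(1-p)$. We will use the joint convexity of the relative entropy $H(\alpha|\beta)$, and the standard inequalities
\begin{equation}\label{eq:entineq}
 \log\int e^f\,d\beta\geq\int f\,d\alpha-H(\alpha|\beta),\qquad
 \log\beta(A)\geq-\frac{H(\alpha|\beta)+\log2}{\alpha(A)},
\end{equation}
for bounded $f$ and $\alpha(A)>0$.

\section{Quenched rates along a line}\label{sec:rates}

Call $(n,x)$ a \emph{state} if $n\geq0$, $x\in\Z^d$ and $|x|\equiv n\pmod 2$. Its \emph{deviation} is $|x-n\xi|$. Because $|\xi|<1$, the walk has spare time with which to correct a deviation.

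\begin{lem}\label{lem:fill}
Let $(m,y)$ and $(n,x)$ be states whose deviations add up to at most $\rho(n-m)$. Then there is a nearest-neighbor path of length $n-m$ from $y$ to $x$. In particular, $c_{n-m}(y,x)\leq K(n-m)$.
\end{lem}

\begin{proof}
We have $|x-y|\leq(n-m)|\xi|+\rho(n-m)=n-m$, and $|x-y|$ has the parity of $n-m$.
\end{proof}

Let $x_m=x_m(u)=[u+mv]$. Then $x_0=0$, and $(mk,x_m)$ is a state with deviation at most $2d$. The level of $x_m$ is $m-1$ or $m$, and the levels of neighboring sites differ by at most one. Define
\[
 C_m(u,\w)=c_{mk}(0,x_m(u)),
\]
so that $nR_n(\w)=C_{n/k}(0,\w)$. By Lemma \ref{lem:fill} we have $0\leq C_m\leq Kmk$, and clearly $C_{m+m'}\leq C_m+C_{m'}\circ\theta^m$. For $Q\in\M$, Kingman's subadditive ergodic theorem shows that $C_m/(mk)$ converges $Q$-a.s.\ and in $L^1(Q)$. We set
\[
 I_Q=\lim_{m\to\infty}\frac{E_Q[C_m]}{mk},\qquad Q\in\M .
\]
If $Q\in\M^e$, then $I_Q$ is also the almost sure limit.

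\begin{lem}\label{lem:rates}
\leavevmode
\begin{enumerate}
\item If $Q\in\M^e$, then \eqref{eq:local} and its version with $\limsup$ hold $Q$-a.s.
\item For $\PP$-a.e.\ $\w$, $C_m(u,\w)/(mk)\to I_q(\xi)$ uniformly in $u$.
\item $-\frac1n\log\EE[e^{-nR_n}]\to I_a(\xi)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $0<\delta<\rho/2$, let $P_n^\delta=P_\w(|X_n-n\xi|\leq\delta n)$. For all $(u,\w)$,
\begin{align}
 e^{-C_m}&\geq\kappa^{mk-n}P_n^\delta &&\text{if }\rho(mk-n)\geq\delta n+2d,\label{eq:comp1}\\
 P^\delta_n&\geq e^{-C_m} &&\text{if }m=\lfloor n/k\rfloor\text{ and }\delta n\geq2d+2k.\label{eq:comp2}
\end{align}
The first bound follows from Lemma \ref{lem:fill}. The second holds because a step changes the deviation by at most $2$.

Use \eqref{eq:comp2}, and use \eqref{eq:comp1} with the smallest admissible $m$. This shows that $Q$-a.s.\ all limit points of $-\frac1n\log P_n^\delta$ lie in $[I_Q-K\delta/\rho,\,I_Q]$, which proves (1).

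Next let $m$ be large, and put $n=\lfloor mk(1-2\delta/\rho)\rfloor$. Then for every $u$,
\[
 \kappa^{mk-n}P_n^\delta\leq e^{-C_m}\leq P_{mk}^\delta .
\]
Applying the quenched LDP and letting $\delta\downarrow0$ gives (2). Taking expectations and applying the averaged LDP gives (3).
\end{proof}

\begin{lem}\label{lem:erg}
Let $M\geq1$, and let $\lambda$ be an ergodic invariant measure for the rotation of $\T\cong\R^d/2\Z^d$ by $Mv$. Then $\lambda\otimes\PP$ is invariant and ergodic under $\theta^M$.
\end{lem}

\begin{proof}
Invariance is clear. Let $f,g$ be bounded functions of $u$ and of finitely many sites, and let $\bar f(u),\bar g(u)$ be their $\PP$-averages. For all large $j$, independence gives
\[
 \int f\cdot(g\circ\theta^{jM})\,d(\lambda\otimes\PP)=\int\bar f(u)\,\bar g(u+jMv)\,\lambda(du).
\]
The Ces\`aro averages of the right side converge to the product of the means.
\end{proof}

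In particular, $\M^e$ contains a trivial law. Every trivial law in $\M^e$ has $h(Q)=0$ and $I_Q=I_q(\xi)$.

\section{Deviations from the quenched rate}\label{sec:tails}

The two estimates in this section will identify the domain and the zero set of $J$. Their proofs adapt block arguments from first passage percolation \cite{Kes}.

\begin{lem}\label{lem:uppertail}
If $r>I_q(\xi)$, then $\frac1n\log\PP(R_n\geq r)\to-\infty$.
\end{lem}

\begin{proof}
Fix $r'\in(I_q(\xi),r)$. By Lemma \ref{lem:rates}(2) there is an $\ell$ with $\EE[C_\ell(u,\cdot)]\leq\ell kr'$ for all $u$. Let $y_j=[j\ell v]$. The balls $B(y_j,\ell k)$ lie in a tube around $\R v$. Since $v\cdot e_1>0$, there is a multiple $z$ of $2e_2$ such that the translates of this tube by $iz$, $i\in\Z$, are disjoint. Fix $b\geq1$, put $m=\lfloor n/(\ell k)\rfloor$, and let
\[
 F^{(i)}=\sum_{j=j_0}^{m-j_0-1}c_{\ell k}(y_j+iz,\,y_{j+1}+iz),\qquad 1\leq i\leq b.
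\]
If $j_0$ is large enough, depending on $b$ but not on $n$, then Lemma \ref{lem:fill} gives $nR_n\leq\min_iF^{(i)}+O(1)$.

The variables $F^{(i)}$ are independent, and each has mean at most $nr'$. Each is a sum of terms in $[0,K\ell k]$, which can be split into a fixed number of families of independent terms. By Hoeffding's inequality, there is a $c>0$ not depending on $b$ such that $\PP(F^{(i)}\geq n(r+r')/2)\leq e^{-cn}$ for large $n$. Hence $\PP(R_n\geq r)\leq e^{-bcn}$ for large $n$, and $b$ was arbitrary.
\end{proof}

The lower tail needs more care, since the walk can spend a long time in one favorable place.

\begin{lem}\label{lem:lowertail}
If $r<I_q(\xi)$, then $\limsup_n\frac1n\log\PP(R_n\leq r)<0$.
\end{lem}

\begin{proof}
Write $I=I_q$, and note that $0\leq I\leq K$ on the unit ball. We have $p_{|y|+jt}(0,y)\geq\kappa^{|y|}p_t(y,y)^j$ for all $j$. The quenched LDP therefore implies that a.s.\ $p_t(y,y)\leq e^{-tI(0)}$ for all $y$ and $t$. Closing a path into a loop, we obtain
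\begin{equation}\label{eq:loop}
 p_t(y,y')\leq e^{K|y-y'|-tI(0)}\qquad\text{for all }y,y',t,\quad\PP\text{-a.s.}
\end{equation}

Fix $\e\in(0,1)$. Choose $\delta>0$ such that $(K+1)d\delta\leq\e/2$, and such that $I$ differs by at most $\e/2$ at points of the unit ball within distance $2d\delta$. For a large integer $L$, partition $\Z^d$ into cubes of side $\lfloor\delta L\rfloor$. Call a cube \emph{good} if
\[
 p_L(y,y')\leq\exp\Bigl\{-L\Bigl(I\bigl(\tfrac{y'-y}L\bigr)-2\e\Bigr)\Bigr\}
 \quad\text{for all $y$ in the cube and $y'\in B(y,L)$},
\]
and \emph{bad} otherwise. By the quenched LDP and compactness, a.s.\ we have $p_t(0,x)\leq e^{-t(I(x/t)-\e)}$ for all large $t$ and all $x\in B(0,t)$. For $y$ in the cube of the origin and $y'\in B(y,L)$,
\[
 p_L(y,y')\leq e^{Kd\delta L}\,p_{L+|y|}(0,y')
 \qquad\text{and}\qquad
 \Bigl|\frac{y'}{L+|y|}-\frac{y'-y}L\Bigr|\leq2d\delta .
\]
So this cube is a.s.\ good for large $L$, and the probability $\alpha_L$ that a given cube is bad tends to zero.

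Let $q\geq1$. A \emph{chain} is a sequence of at most $q$ distinct cubes, starting with the cube of the origin, in which consecutive cubes are within distance $L$. For large $L$, each cube is within distance $2L$ of at most $A$ cubes, where $A\geq2$ depends only on $\delta$ and $d$. Cubes at mutual distances greater than $2L$ are bad independently. Hence the probability that some chain contains $\e q$ or more bad cubes is at most $A^q2^q\alpha_L^{\e q/A}$. Fix $L$ so large that this is at most $e^{-q}$, and that $2(2L+1)^{4d}\leq e^{\e L}$.

Suppose that there is no such chain and that \eqref{eq:loop} holds. We claim that
\begin{equation}\label{eq:claim}
 p_{qL}(0,x)\leq\exp\Bigl\{-qL\Bigl(I\bigl(\tfrac x{qL}\bigr)-(K+5)\e\Bigr)\Bigr\}
 \qquad\text{for all }x\in B(0,qL).
\end{equation}
Given a path from $0$ to $x$, let $Y_i$ be its position at time $iL$. Put $i_0=0$. Let $j_a$ be the last index $j\leq q$ for which $Y_j$ is in the cube of $Y_{i_a}$, and if $j_a<q$ put $i_{a+1}=j_a+1$. This stops with $j_m=q$ for some $m\leq q$, and the cubes of $Y_{j_0},\dots,Y_{j_{m-1}}$ form a chain. There are at most $2^q(2L+1)^{2d(q+1)}\leq e^{\e qL}$ possibilities for these indices and the corresponding positions. Each has quenched probability at most
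\[
 \prod_{a\leq m}p_{(j_a-i_a)L}(Y_{i_a},Y_{j_a})\ \prod_{a<m}p_L(Y_{j_a},Y_{i_{a+1}}).
\]
Put $\zeta_a=(Y_{i_{a+1}}-Y_{j_a})/L$. Bound the first product by \eqref{eq:loop}. In the second, use the definition of a good cube, and bound the factors from bad cubes by $1\leq e^{-L(I(\zeta_a)-K)}$. The logarithm of the whole expression is then at most
\[
 -L\Bigl((q-m)I(0)+\sum_{a<m}I(\zeta_a)\Bigr)+(K+3)\e qL .
\]
By convexity, the term in parentheses is at least $qI(q^{-1}\sum_a\zeta_a)$. The point $q^{-1}\sum_a\zeta_a$ is within $2d\delta$ of $x/(qL)$, and \eqref{eq:claim} follows.

Finally, with $q=\lfloor n/L\rfloor$ we have $e^{-nR_n}\leq\sum_{x\in B([n\xi],L)}p_{qL}(0,x)$. So for large $n$, we have $R_n\geq I(\xi)-(K+6)\e$ with probability at least $1-e^{-q}$.
\end{proof}

\section{Proof of the LDP for the quenched probabilities}\label{sec:ldp}

Throughout this section we write $j_n(r)=-\frac1n\log\PP(R_n\leq r)$.

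\subsection{Upper bound}

The following proposition turns a favorable event at one scale into an ergodic law with nearly the same cost and entropy. We allow a mixture of two events in order to prove that $J$ is convex.

\begin{prop}\label{prop:build}
For every $\e>0$, the following holds for all large multiples $n$ of $k$. If $j_n(r_1)$ and $j_n(r_2)$ are finite and $t\in[0,1]$, then there is a $Q\in\M^e$ with
\[
 I_Q\leq tr_1+(1-t)r_2+2\e,\qquad h(Q)\leq t\,j_n(r_1)+(1-t)\,j_n(r_2)+\e .
\]
\end{prop}

\begin{proof}
Note that $r_1,r_2\geq0$, and put $\bar r=tr_1+(1-t)r_2$.

\emph{Step 1: reduction to a thin set.}
Fix $L$ with $(2L+1)^{2d}\leq e^{\e L}$. For $n\geq L$, let $q=\lceil n/L\rceil\leq2n/L$ and $n_i=\min(iL,n)$. A \emph{skeleton} is a sequence $y=(y_0,\dots,y_q)$ giving the positions at times $n_0,\dots,n_q$ of some path from $0$ to $[n\xi]$. There are at most $(2L+1)^{dq}\leq e^{\e n}$ skeletons. We call
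\[
 c(y,\w)=\sum_{i<q}c_{n_{i+1}-n_i}(y_i,y_{i+1})
\]
the cost of $y$. Its $i$th term lies in $[0,KL]$ and depends only on the environment in $B(y_i,L)$.

Since $e^{-nR_n}=\sum_ye^{-c(y,\w)}$, on the event $\{R_n\leq r\}$ some skeleton has cost at most $n(r+\e)$. So for $\tau=1,2$ there is a deterministic skeleton $y^\tau$ such that
\[
 A_\tau=\{c(y^\tau,\w)\leq n(r_\tau+\e)\}
 \quad\text{satisfies}\quad
 \PP(A_\tau)\geq e^{-n(j_n(r_\tau)+\e)} .
\]
Let $\nu=t\,\PP(\cdot|A_1)+(1-t)\,\PP(\cdot|A_2)$. By convexity,
\begin{equation}\label{eq:nuent}
 H(\nu|\PP)\leq n\bigl(t\,j_n(r_1)+(1-t)\,j_n(r_2)+\e\bigr).
\end{equation}
Let $W$ be the union of the balls $B(y_i^\tau,L)$ over $i<q$ and $\tau=1,2$. Then $W\subset B(0,2n)$, but $W$ has at most $2n(2L+1)^d$ sites.

\emph{Step 2: placing copies along the line.}
Let $D=\lceil n^{2/3}\rceil$, and let $g$ be the smallest multiple of $k$ with $\rho g\geq6dD$. Put $N=n+g$ and $M=N/k$. Take the following independent random objects:
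\begin{itemize}
\item a pair $(u,\w^*)$ with law $\lambda\otimes\PP$, where $\lambda$ is as in Lemma \ref{lem:erg};
\item i.i.d.\ displacements $z_j$, $j\in\Z$, uniform on $\{0,2,\dots,2D-2\}^d$;
\item i.i.d.\ pairs $(\tau_j,\w^{(j)})$, $j\in\Z$, where $\tau_j$ equals $1$ with probability $t$ and $2$ otherwise, and $\w^{(j)}$ has conditional law $\PP(\cdot|A_{\tau_j})$.
\end{itemize}
Set $a_j=[u+(jN+g)\xi]+z_j$ and $W_j=a_j+W$. Define
\[
 \w_x=\begin{cases}
 \w^{(j)}_{x-a_j}&\text{if $x\in W_j$ and $x\notin W_{j'}$ for all $j'\neq j$},\\
 \w_x^*&\text{if there is no such $j$}.
 \end{cases}
\]
Let $Q^\circ$ be the law of $(u,\w)$. If we apply $\theta^M$ to $(u,\w^*)$ and shift the index $j$ by one, then $(u,\w)$ is replaced by $\theta^M(u,\w)$. Thus $(Q^\circ,\theta^M)$ is a factor of the product of an ergodic system and a Bernoulli shift, and so it is ergodic. It follows that
\[
 Q=\frac1M\sum_{i=0}^{M-1}Q^\circ\circ\theta^{-i}
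\]
belongs to $\M^e$.

\emph{Step 3: the entropy.}
Condition on $u$ and $(z_j)$. The law of $\w$ is then a product of marginals of translates of $\nu$, one for each $j$, and of copies of $\mu$. Any $m$ consecutive levels meet at most $m/M+O(1)$ of the sets $W_j$, where the constant may depend on $n$ but not on $m$. Convexity gives
\[
 H_{[0,m)}(Q)\leq\frac1M\sum_{i=0}^{M-1}H_{[i,i+m)}(Q^\circ)\leq\Bigl(\frac mM+O(1)\Bigr)H(\nu|\PP).
\]
Hence $h(Q)\leq H(\nu|\PP)/N$, and the bound on $h(Q)$ follows from \eqref{eq:nuent}.

\emph{Step 4: the cost.}
We let the walk follow the skeleton $a_j+y^{\tau_j}$ between times $jN+g$ and $(j+1)N$, for $0\leq j<m$. The states at the two ends of this stretch have deviations at most $2dD$ and $2dD+2d$. By Lemma \ref{lem:fill}, each gap of duration $g$ can be crossed at cost at most $Kg$. This includes an initial gap starting from $(0,0)$ and a final gap ending at $(mN+g,x_{mM+g/k})$.

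Call the $i$th piece of the $j$th skeleton \emph{damaged} if $B(a_j+y_i^{\tau_j},L)$ meets $W_{j'}$ for some $j'\neq j$. An undamaged piece has the same cost as the corresponding piece in $\w^{(j)}$, and a damaged piece costs at most $KL$. Therefore
\begin{equation}\label{eq:route}
 C_{mM+g/k}\leq(m+1)Kg+\sum_{j<m}n(r_{\tau_j}+\e)+KL\,\#\{\text{damaged pieces with }0\leq j<m\}.
\end{equation}
If $W_j$ meets $W_{j'}$, then $|j-j'|N|\xi|\leq4n+4dD$. For large $n$ this leaves at most $10/|\xi|$ values of $j'\neq j$. For each of them, $z_{j'}$ is independent of $(u,z_j,\tau_j)$, and at most $(2L+1)^d\,\#W$ of its $D^d$ values make $W_{j'}$ meet a given ball of radius $L$. So a piece is damaged with probability at most
\[
 \frac{20(2L+1)^{2d}}{|\xi|}\cdot\frac n{D^d}=O(n^{-1/3}),
\]
where we used $d\geq2$.

Since $Q^\circ\leq MQ$, the convergence $C_m/(mk)\to I_Q$ holds $Q^\circ$-a.s., and it is bounded. Take expectations in \eqref{eq:route}, divide by $mN+g$ and let $m\to\infty$. This gives
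\[
 I_Q\leq\bar r+\e+Kg/n+O(n^{-1/3}),
\]
with a constant that does not depend on $r_1$, $r_2$ or $t$. As $g=O(n^{2/3})$, the right side is at most $\bar r+2\e$ for large $n$.
\end{proof}

\subsection{Lower bound}

The lower bound is a change of measure, as in \cite{CGZ} and \cite[Section 5.3]{Pet}. We first cut the path into pieces of fixed duration, so that it uses essentially only the levels between its endpoints. The second part of the lemma is needed in Section \ref{sec:min}.

\begin{lem}\label{lem:change}
\leavevmode
\begin{enumerate}
\item If $Q\in\M^e$ and $I_Q<r$, then $\liminf_n\frac1n\log\PP(R_n<r)\geq-h(Q)$.
\item If $Q\in\M$ and $s>0$, then $\liminf_n\frac1n\log\EE[e^{-snR_n}]\geq-sI_Q-h(Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $h(Q)<\infty$. Fix $\ell\geq1$, and let
\[
 m=\Bigl\lfloor\frac{n-2k}{\ell k}\Bigr\rfloor,\qquad F=\sum_{j<m}C_\ell\circ\theta^{j\ell}.
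\]
By subadditivity and Lemma \ref{lem:fill},
\begin{equation}\label{eq:RF}
 nR_n(\w)\leq F(u,\w)+K(\ell+2)k\qquad\text{for all }(u,\w).
\end{equation}
With $a=\ell k+1$, the function $F$ is measurable with respect to $\G_{[-a,m\ell+a)}$. By \eqref{eq:hdef}, the entropy of $Q$ on this $\sigma$-field is at most $(n+2ak)h(Q)$.

The first inequality in \eqref{eq:entineq}, with $\beta=\lambda_Q\otimes\PP$, now bounds the limit inferior in (2) from below by $-sE_Q[C_\ell]/(\ell k)-h(Q)$. Letting $\ell\to\infty$ proves (2).

For (1), fix $r'\in(I_Q,r)$, and let $A=\{F<m\ell kr'\}$. By stationarity and Markov's inequality,
\[
 Q(A^c)\leq\eta_\ell:=\frac{E_Q|C_\ell/(\ell k)-I_Q|}{r'-I_Q},
\]
and $\eta_\ell\to0$ because $Q$ is ergodic. By \eqref{eq:RF}, we have $\PP(R_n<r)\geq(\lambda_Q\otimes\PP)(A)$ for large $n$. The second inequality in \eqref{eq:entineq} then bounds the limit inferior in (1) from below by $-h(Q)/(1-\eta_\ell)$, for large $\ell$. Let $\ell\to\infty$.
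\end{proof}

\subsection{Proof of Theorem \ref{th:ldp}}

For $r\in\R$, let
\[
 J_0(r)=\inf\{h(Q):Q\in\M^e,\ I_Q<r\},\qquad J_*(r)=\sup_{\e>0}J_0(r+\e).
\]
The function $J_*$ is non-increasing and right-continuous, hence lower semicontinuous. It equals $J$ on $(-\infty,I_q(\xi)]$, and it is infinite for $r<0$. Lemma \ref{lem:change}(1), and Proposition \ref{prop:build} with $t=1$ and $r_1=r_2=r$, give
\begin{equation}\label{eq:sandwich}
 J_*(r)\leq\liminf_{n\to\infty}j_n(r)\leq\limsup_{n\to\infty}j_n(r)\leq J_0(r).
\end{equation}

Suppose that $J_*(r_1)$ and $J_*(r_2)$ are finite. Apply Proposition \ref{prop:build} at $r_1+\e$ and $r_2+\e$, and let $n\to\infty$ using \eqref{eq:sandwich}. We get
\[
 J_0\bigl(tr_1+(1-t)r_2+4\e\bigr)\leq tJ_*(r_1)+(1-t)J_*(r_2)+\e .
\]
Thus $J_*$ is convex. A trivial law shows that $J_*(I_q(\xi))=0$. Lemma \ref{lem:lowertail} and \eqref{eq:sandwich} show that $J_*(r)>0$ for $r<I_q(\xi)$. So $J$ is a good convex rate function with a unique zero, and it is strictly decreasing where it is finite.

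Let $F$ be closed. The upper bound is trivial if $I_q(\xi)\in F$. Otherwise, the part of $F$ above $I_q(\xi)$ is negligible by Lemma \ref{lem:uppertail}. If the part below is nonempty, it has a largest point $r$, and the first inequality in \eqref{eq:sandwich} gives the upper bound.

For the lower bound, suppose that $J(r)<\infty$, and let $\delta>0$. By \eqref{eq:sandwich},
\[
 \limsup_{n\to\infty}j_n(r+\delta)\leq J(r)<J(r-\delta)\leq\liminf_{n\to\infty}j_n(r-\delta).
\]
Hence $\liminf_n\frac1n\log\PP(r-\delta<R_n\leq r+\delta)\geq-J(r)$. \qed

\subsection{Proofs of Corollary \ref{cor:moments} and Theorem \ref{th:formula}}

Since $0\leq R_n\leq K$, Varadhan's lemma \cite[Theorem 4.3.1]{DZ} shows that $\phi(s)$ exists and
\[
 \phi(s)=\inf_r\{sr+J(r)\}.
\]
If $J(r)<\infty$ and $\e>0$, then some $Q\in\M^e$ has $I_Q<r+\e$ and $h(Q)\leq J(r)+\e$. Conversely, for any $Q\in\M^e$, the point $r=\min\{I_Q,I_q(\xi)\}$ satisfies $J(r)\leq h(Q)$. These two observations prove \eqref{eq:moments}.

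For every $\e>0$ we have
\[
 \min\bigl\{I_q(\xi)-\e,\ J(I_q(\xi)-\e)/s\bigr\}\leq\phi(s)/s\leq I_q(\xi),
\]
so $\phi(s)/s\to I_q(\xi)$ as $s\downarrow0$. Lemma \ref{lem:rates}(3) says that $\phi(1)=I_a(\xi)$, and this gives Theorem \ref{th:formula}. \qed

\medskip

The argument works with $\M^e$ replaced by any subset that contains a trivial law and the laws built in Proposition \ref{prop:build}. This proves the claim in Remark \ref{rem:tube}.

\section{Minimizers of the variational formula}\label{sec:min}

Theorem \ref{th:min} follows from the case $s=1$ of the next proposition, since trivial laws give the value $I_q(\xi)$.

\begin{prop}\label{prop:strict}
If $Q\in\M^e$ is not trivial and $s>0$, then $\phi(s)<sI_Q+h(Q)$.
\end{prop}

The idea is to move the defect sideways at rare random levels. If this is done with frequency $p$, the walk can follow at a cost of order $p$. On the other hand, the position of the defect is now uncertain, which lowers the relative entropy by order $p\log(1/p)$. A similar balance of rare insertions against their entropy is familiar for self-avoiding walks in slabs \cite{HW}.

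\begin{proof}
We may assume that $h(Q)<\infty$. Let $w=2e_2$, and note that translation by $w$ preserves levels. Choose $p,\eta\in(0,\frac12)$ such that
\begin{equation}\label{eq:peta}
 \Ent(p)-\Ent(\eta)>4sKkp/\rho .
\end{equation}
This is possible because $\Ent(p)/p\to\infty$ as $p\downarrow0$.

\emph{Step 1: a translation can be detected.}
Let $Q'$ be the law of $(u,T_{-w}\w)$ under $Q$. Then $Q'\in\M^e$, and we claim that $Q'\neq Q$.

Suppose otherwise. For $\lambda_Q$-a.e.\ $u$, the conditional law $Q_u$ of $\w$ is then $T_w$-invariant, and it has finite entropy relative to $\PP$ on every slab $\{a\leq\lev x<b\}$. A finite subset $V$ of such a slab has infinitely many disjoint translates by multiples of $w$. They all lie in the slab and carry the same entropy. By superadditivity, that entropy is zero. Thus $Q_u=\PP$, contrary to the assumption that $Q$ is not trivial.

So there are an integer $a$ and an event in $\G_{[-a,a)}$ to which $Q$ and $Q'$ give different probabilities. Apply the ergodic theorem to the frequency of this event along $\theta^a,\dots,\theta^{\ell-a}$. We obtain an integer $\ell$ and an event $E\in\G_{[0,\ell)}$ with
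\begin{equation}\label{eq:test}
 Q(E)\geq1-\eta,\qquad Q'(E)\leq\eta .
\end{equation}

\emph{Step 2: the sheared law.}
Let $(\sigma_j)_{j\in\Z}$ be the stationary Markov chain on $\{0,1\}$ that changes state with probability $p$, and let $U$ be uniform on $\{0,\dots,\ell-1\}$. Take $\sigma$, $U$ and $(u,\w)\sim Q$ independent. The sequence $\chi_i=\sigma_{\lfloor(i-U)/\ell\rfloor}$ is stationary, and $\chi_i\neq\chi_{i+1}$ with probability $p/\ell$. Define
\[
 \Psi(x)=x+\chi_{\lev x}w,\qquad\tilde\w_{\Psi(x)}=\w_x .
\]
The map $\Psi$ is a bijection of $\Z^d$ that preserves levels. The law $\tilde Q$ of $(u,\tilde\w)$ belongs to $\M$.

\emph{Step 3: the entropy.}
We claim that
\begin{equation}\label{eq:entgain}
 h(\tilde Q)\leq h(Q)-\frac{\Ent(p)-\Ent(\eta)}{\ell k}.
\end{equation}
Fix $m\geq1$, and write $\G=\G_{[0,(m+1)\ell)}$ and $H=H_{[0,(m+1)\ell)}$. Let $\tilde Q_U$ and $\tilde Q_{U,\sigma}$ be the conditional laws of $(u,\tilde\w)$ given $U$ and given $(U,\sigma)$. Permuting the sites within each level preserves $\PP$, so $H(\tilde Q_{U,\sigma})=H(Q)$.

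Fix the value of $U$. On $\G$, the law $\tilde Q_U$ is a finite mixture of the laws $\tilde Q_{U,\sigma}$. The average relative entropy of the components of a mixture equals the relative entropy of the mixture plus the mutual information between the index and the sample. Thus
\[
 H(Q)=H(\tilde Q_U)+\mathcal I,
\]
where $\mathcal I$ is the mutual information between $\sigma$ and the observation of $(u,\tilde\w)$ on $\G$.

For $0\leq j<m$, let $\hat\sigma_j=0$ if $\theta^{U+j\ell}(u,\tilde\w)\in E$, and $\hat\sigma_j=1$ otherwise. These are functions of that observation. On the levels in $[U+j\ell,U+(j+1)\ell)$ we have $\tilde\w=T_{-\sigma_jw}\w$. So \eqref{eq:test} shows that $\hat\sigma_j\neq\sigma_j$ with probability at most $\eta$. By Fano's inequality, the conditional Shannon entropy of $(\sigma_j)_{0\leq j<m}$ given $(\hat\sigma_j)_{0\leq j<m}$ is at most $m\Ent(\eta)$. Its unconditional entropy is at least $m\Ent(p)$. Hence $\mathcal I\geq m(\Ent(p)-\Ent(\eta))$.

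Averaging over $U$ and using convexity, we get
\[
 H(\tilde Q)\leq H(Q)-m\bigl(\Ent(p)-\Ent(\eta)\bigr).
\]
Dividing by $(m+1)\ell k$ and letting $m\to\infty$ proves \eqref{eq:entgain}.

\emph{Step 4: the cost.}
We claim that
\begin{equation}\label{eq:costloss}
 I_{\tilde Q}\leq I_Q+\frac{4Kp}{\rho\ell}.
\end{equation}
Let $n=mk$, and let $\gamma$ be a path of length $n$ from $0$ to $x_m$. Call a step from $x$ to $x+e$ \emph{broken} if $\chi_{\lev x}\neq\chi_{\lev{x+e}}$, and let $\beta(\gamma)$ be the number of broken steps. Let $\bar\beta$ be the mean of $\beta$ under $P_\w(\cdot\,|X_n=x_m)$. Since $\chi$ is independent of $(u,\w)$, the expectation of $\bar\beta$ is at most $np/\ell$. By Markov's inequality, the paths with $\beta(\gamma)\leq2\bar\beta$ have total $P_\w$-probability at least $\frac12e^{-C_m}$.

To each such path we associate a new path. It first goes from $0$ to $\Psi(0)$ in zero or two steps. It then makes the steps of $\gamma$ in order. After a broken step from $x$ to $x+e$, it makes two extra steps parallel to $e_2$, from $\Psi(x)+e$ to $\Psi(x+e)$. At the end it goes from $\Psi(x_m)$ to $x_m$ in zero or two steps. It arrives at an even time $n'$ with $0\leq n'-n\leq4\bar\beta+4$.

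Let $N$ be the smallest multiple of $k$ with $\rho(N-n)\geq4\bar\beta+4+4d$. The deviations of $(n',x_m)$ and $(N,x_{N/k})$ add up to at most
\[
 4d+(1-\rho)(n'-n)\leq\rho(N-n').
\]
By Lemma \ref{lem:fill}, we can extend the new path so that it ends at $x_{N/k}$ at time $N$.

Given $u$ and $\chi$, one recovers $\gamma$ by reading the new path from its beginning, so the map is injective. Each step inherited from $\gamma$ has the same probability in $\tilde\w$ as it had in $\w$. Each of the other $N-n$ steps has probability at least $\kappa$. Since $N\geq n$, it follows that
\[
 \frac{C_{N/k}(u,\tilde\w)}N\leq\frac{C_m(u,\w)+\log2+K(N-n)}n .
\]
As $m\to\infty$, the left side converges a.s.\ to a variable with mean $I_{\tilde Q}$, by Kingman's theorem. The expectation of $N-n$ is at most $4np/(\rho\ell)+O(1)$. Fatou's lemma now gives \eqref{eq:costloss}.

\emph{Conclusion.}
By Lemma \ref{lem:change}(2), \eqref{eq:entgain}, \eqref{eq:costloss} and \eqref{eq:peta},
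\[
 \phi(s)\leq sI_{\tilde Q}+h(\tilde Q)
 \leq sI_Q+h(Q)-\frac{\Ent(p)-\Ent(\eta)-4sKkp/\rho}{\ell k}<sI_Q+h(Q).\qedhere
\]
\end{proof}

\appendix

\section{A Gibbs environment without an averaged LDP}\label{sec:gibbs}

Here we prove Theorem \ref{th:gibbs}. Consider a ferromagnetic Ising model on $\Z^{d-1}$ in zero field whose plus state has positive magnetization. For $d\geq3$ we take the nearest-neighbor model at low temperature. For $d=2$ we take the couplings $|x-y|^{-3/2}$ at low temperature \cite{Dys}. Let $\eta^{(i)}$, $i\in\Z$, be independent samples of the plus state, and let $(s_i)_{i\in\Z}$ be an independent stationary ergodic sequence of signs. Put
\[
 \sigma_{(i,y)}=s_i\,\eta^{(i)}_y,\qquad(i,y)\in\Z\times\Z^{d-1}.
\]
This field is translation invariant, and it is ergodic under the shift by $e_1$. Given $(s_i)$, it is Gibbs for the interaction that acts within each layer and does not couple different layers. A mixture of Gibbs measures is Gibbs, so $\sigma$ is a Gibbs field.

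Choose $\pi_\pm\in\Sigma$ with $\pi_+(e_1)>\pi_-(e_1)$, taking $\kappa<\frac1{2d}$. Let $m_\pm$ be the conditional mean of $\w_{(i,y)}(e_1)$ given $s_i=\pm$. Then $m_+>m_->0$.

It remains to choose $(s_i)$. Let $n_1=2$, $N_j=jn_j$ and $n_{j+1}=\lceil\exp(N_j^2)\rceil$. A word of type $j$ consists of $n_j$ plus signs followed by $n_j$ minus signs. Concatenate i.i.d.\ words, choosing type $j$ with probability proportional to $n_j^{-3}$. The mean length is finite, so this process has a stationary ergodic version $(s_i)$. In it, a word of type $j$ starts at a given site with probability $cn_j^{-3}$, for a constant $c>0$.

Suppose that an averaged LDP holds, with rate function $I$. Since
\[
 \EE P_\w(X_{n_j}=n_je_1)\geq cn_j^{-3}m_+^{n_j},
\]
the upper bound for the closed set $\{e_1\}$ gives $I(e_1)\leq-\log m_+$. The lower bound then implies that for every $\delta\in(0,\frac12)$,
\begin{equation}\label{eq:false}
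 \liminf_{n\to\infty}\frac1n\log\EE P_\w\bigl(X_n\cdot e_1>(1-\delta)n\bigr)\geq\log m_+ .
\end{equation}

Now take $n=N_j$ and $n'=\lfloor(1-\delta)n\rfloor$. A path in the event in \eqref{eq:false} has fewer than $\delta n$ steps other than $e_1$. So there are at most $e^{n(\Ent(\delta)+\delta\log 2d)}$ such paths. Each of them steps from layer $i$ to layer $i+1$ at least once for every $0\leq i<n'$. The layers are independent given $(s_i)$, so the averaged probability of the path is at most $\EE\prod_{i<n'}m_{s_i}$.

The interval $[0,n)$ meets a word of type greater than $j$ with probability at most
\[
 \sum_{i>j}cn_i^{-3}(2n_i+n)=O(e^{-n^2}).
\]
If it does not, then $[0,n')$ contains at most $n'/2+n_j=n'/2+o(n)$ plus signs. Hence the left side of \eqref{eq:false} is at most
\[
 \Ent(\delta)+\delta\log2d+\frac{1-\delta}2(\log m_++\log m_-).
\]
For small $\delta$ this is less than $\log m_+$, which is a contradiction. \qed

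\end{document}
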